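\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\GKdim}{\operatorname{GKdim}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Noetherian connected graded Hopf algebras in positive characteristic]
{A Noetherian connected graded Hopf algebra in positive characteristic has finite Gelfand--Kirillov dimension}
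\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\K$ be a field of characteristic $p>0$. We prove that every left or right Noetherian connected graded Hopf algebra over $\K$ has finite, integral Gelfand--Kirillov dimension and is Artin--Schelter Gorenstein. The main step is the graded case, in characteristic $p$, of the conjecture that only finite-dimensional Lie algebras have Noetherian enveloping algebras. We prove it for every Lie algebra graded by a torsion-free abelian group whose component of degree zero is finite-dimensional.

The proof resembles an argument of Jia and Zhang, in which the coproduct carries finite generation upwards along a coalgebra filtration. We work with the divided powers of the adjoint module. As an application, if the mod $p$ loop space homology of a simply connected space is Noetherian, then it grows polynomially.
\end{abstract}

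\maketitle

\section*{Introduction}

A graded algebra $A=\bigoplus_{n\ge 0}A_n$ over a field $\K$ is called \textit{connected} if $A_0=\K$. A commutative Noetherian algebra of this kind is affine, so its Gelfand--Kirillov dimension is finite. Without commutativity, Stephenson and Zhang \cite{SZ1997} proved that the growth is subexponential. For Hopf algebras one expects more.

\medskip
\noindent
\textbf{Question 1.}
\textit{Does a Noetherian connected graded Hopf algebra have finite Gelfand--Kirillov dimension?}
\medskip

This is the connected graded case of a question of Andruskiewitsch, Heckenberger and Vendramin \cite[Question 65]{AHV2026}. The structure theory of \cite{ZSL2020} shows how much follows, in characteristic zero, once the dimension is known to be finite. For enveloping algebras, Question~1 is the graded case of a much older problem (see also \cite[Question C]{BG2014} and \cite[Question 4]{A2023}).

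\medskip
\noindent
\textbf{Question 2 \cite{AS1974}.}
\textit{If the enveloping algebra $U(\g)$ is Noetherian, must the Lie algebra $\g$ be finite-dimensional?}
\medskip

Sierra and Walton \cite{SW2014} conjectured a positive answer, and proved in characteristic zero that the Witt algebra and its positive part have non-Noetherian enveloping algebras. Still in characteristic zero, Buzaglo \cite{Bu2023} treated Krichever--Novikov algebras, and Andruskiewitsch and Mathieu \cite{AM2024} treated simple $\mathbb Z^n$-graded Lie algebras with finite-dimensional components. These results depend on explicit models or on classification theorems. In topology, B{\o}gvad and Halperin \cite{BH1986} answered the corresponding question for the rational homotopy Lie algebra of a simply connected finite complex. In characteristic $p$, Question~2 is easy when $\g$ is restricted, because $U(\g)$ is then free over a central polynomial ring in $\dim\g$ variables. We know of no earlier answer for arbitrary positively graded Lie algebras in the published literature.

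In this paper we answer Question~1, and the graded case of Question~2, over every field of positive characteristic. We do not settle either question in characteristic zero, and we do not treat ungraded Lie algebras; Remark~\ref{rmk:limits} says where the two hypotheses enter.

A related result is due to Jia and Zhang \cite{JZ2025,JZ2026}, who showed that a Noetherian Hopf algebra is affine if and only if its Hopf coradical is. They order a set of generators, called letters, compatibly with a coalgebra filtration. The chain condition leaves finitely many irreducible letters, and the triangular form of the coproduct allows the other letters to be rewritten through smaller ones. Finite generation thus passes from the bottom of the filtration to all its steps.

We prove a similar finite generation result for the layers $\Gamma^n$ of the coradical filtration of the divided power coalgebra on $\g$, regarded as $U(\g)$-modules. The grading makes the rewriting elementary, so the word combinatorics of \cite{JZ2026} is not needed. The difficulty is now to count the irreducible letters, since $\Gamma^n$ is not given as a submodule of a finitely generated module. The coproduct solves this by turning them into homology classes of the lower layers. In characteristic $p$ the layer $\Gamma^p$ has at least $\dim\g$ irreducible letters, and so $\g$ is finite-dimensional.

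The paper is arranged as follows. Section~\ref{sec:1} collects the results that we quote, and Section~\ref{sec:2} introduces irreducible letters for graded modules. In Section~\ref{sec:3} we use the coproduct to bound the number of irreducible letters of $\Gamma^n$ (Proposition~\ref{prop:bound}). In Section~\ref{sec:4} we deduce that all layers are finitely generated (Theorem~\ref{thm:layers}), and we obtain:

\medskip
\noindent
\textbf{Theorem A.} (Theorem~\ref{thm:A})\ \
\textit{Let $\operatorname{char}\K>0$, and let $\g$ be a Lie algebra over $\K$ graded by a torsion-free abelian group. Then the following conditions are equivalent:}
\begin{itemize}
\item[(a)] \textit{$U(\g)$ is Noetherian;}
\item[(b)] \textit{$U(\g_0)$ is Noetherian and $\dim \g/\g_0<\infty$.}
\end{itemize}
\textit{In particular, if $\dim\g_0<\infty$, then $U(\g)$ is Noetherian if and only if $\dim\g<\infty$.}
\medskip

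In Section~\ref{sec:5} we use Theorem~A to show that the degrees of the primitive elements of a Noetherian connected graded Hopf algebra are sparse. This forces a primitive element to be central (Proposition~\ref{prop:central}). Section~\ref{sec:6} then answers Question~1. No cocommutativity is assumed.

\medskip
\noindent
\textbf{Theorem B.} (Theorem~\ref{thm:B})\ \
\textit{Let $\operatorname{char}\K>0$, and let $H$ be a connected graded Hopf algebra over $\K$. Then the following conditions are equivalent:}
\begin{itemize}
\item[(a)] \textit{$H$ is left or right Noetherian;}
\item[(b)] \textit{$H$ can be reduced to $\K$ in finitely many steps, each of which factors out one homogeneous central primitive element.}
\end{itemize}
\textit{When they hold, $\GKdim H$ is a non-negative integer.}
\medskip

Brown and Goodearl asked whether Noetherian Hopf algebras are Gorenstein (see \cite{BG1997,BG2014}). In Section~\ref{sec:7} we confirm this for the present class, and we give an application to loop spaces (Corollary~\ref{cor:loops}).

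\medskip
\noindent
\textbf{Theorem C.} (Theorem~\ref{thm:C})\ \
\textit{Let $\operatorname{char}\K>0$. A Noetherian connected graded Hopf algebra $H$ over $\K$ is Artin--Schelter Gorenstein of dimension $\GKdim H$. It is also Auslander--Gorenstein and Cohen--Macaulay.}
\medskip

Several ideas are borrowed. The complex of Section~\ref{sec:3} is the homological form of the Weil algebra \cite{Ca1951}. Its filtration was used in \cite{GFF1974} to relate the cohomology of a Lie algebra with trivial and with coadjoint coefficients, and the quadratic case of Proposition~\ref{prop:bound} corresponds to constructions of Koszul \cite{Ko1950} and Pirashvili \cite{Pi1994}. The separate treatment of odd elements in Section~\ref{sec:5} has a precedent in \cite{BH1986}. Condition (b) of Theorem~B is modelled on the elliptic Hopf algebras of F\'elix, Halperin and Thomas \cite{FHT1991}.

\section{Preliminaries}\label{sec:1}

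The field $\K$ is arbitrary unless its characteristic is specified. Noetherian means left and right Noetherian.

\subsection{Connected graded algebras}
\quad

Let $A$ be a connected graded algebra. We write $A^+=\bigoplus_{n>0}A_n$ and regard $\K=A/A^+$ as an $A$-module. An element $x$ is \textit{normal} if $xA=Ax$.

Suppose that $A$ is left Noetherian. A finitely generated left module $M$ then has a resolution by free modules of finite rank, so
\begin{equation}\label{eq:tor}
\dim\Tor^A_j(\K,M)<\infty\qquad\text{for all } j\ge 0 .
\end{equation}
The spaces $\Tor_1^A(\K,\K)$ and $\Tor_2^A(\K,\K)$ count the generators and the relations in a minimal presentation of $A$. Hence $A$ is finitely presented. In particular it is affine, and each $A_n$ is finite-dimensional.

A Noetherian connected graded algebra $A$ is \textit{Artin--Schelter Gorenstein of dimension $d$} if, on each side, it has injective dimension $d$, the space $\Ext^d_A(\K,A)$ is one-dimensional, and $\Ext^i_A(\K,A)=0$ for $i\ne d$.

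\begin{lemma}\label{lem:graded}
Let $A$ be a connected graded algebra, and let $x\in A^+$ be homogeneous and normal.
\begin{itemize}
\item[(a)] \cite[Lemma 8.2]{ATV1990} If $A/Ax$ is Noetherian, then so is $A$.
\item[(b)] \cite[Theorem 3.6]{Le1992} If $A$ is Noetherian, $x$ is not a zero divisor, and $A/Ax$ has injective dimension $d<\infty$ on both sides, then $A$ has injective dimension $d+1$ on both sides.
\end{itemize}
\end{lemma}

The next result is used only for the last assertion of Theorem~C.

\begin{lemma}\cite{Zh1997}\label{lem:zhang}
Let $A$ be a Noetherian connected graded algebra of finite injective dimension on both sides. Suppose that every graded prime factor of $A$ other than $\K$ contains a non-zero homogeneous normal element of positive degree. Then $A$ is Auslander--Gorenstein and Cohen--Macaulay.
\end{lemma}

\subsection{Connected graded Hopf algebras}
\quad

We use the conventions of Milnor and Moore \cite{MM1965}. Thus tensor products of graded algebras obey the Koszul sign rule, and for homogeneous $a,b$ of degrees $|a|,|b|$ we put
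\[
[a,b]=ab-(-1)^{|a||b|}ba .
\]
A homogeneous element $x$ is \textit{central} if $[a,x]=0$ for all homogeneous $a$. Such an element is normal. An ordinary graded Hopf algebra, without signs, fits these conventions once its degrees are doubled, so our results cover both notions.

Let $H$ be a connected graded Hopf algebra. Its coproduct is triangular: for $h\in H_n$ with $n>0$,
\begin{equation}\label{eq:triangular}
\Delta(h)=h\otimes 1+1\otimes h+\sum h'\otimes h'',\qquad 0<|h'|,|h''|<n .
\end{equation}
We denote the graded space of primitive elements by $P(H)$. The antipode $S$ is bijective, and the map $h\mapsto(-1)^{n(n-1)/2}S(h)$, for $h\in H_n$, is an anti-automorphism of the underlying ring. So $H$ is left Noetherian if and only if it is right Noetherian.

Suppose that $\operatorname{char}\K=p>0$. A homogeneous element is called \textit{even} if its degree is even or $p=2$, and \textit{odd} otherwise. A graded subspace is \textit{restricted} if it is closed under $[\,,\,]$ and under $p$-th powers of even elements. For example, $P(H)$ is restricted. We write $u(L)$ for the restricted enveloping algebra of a restricted subspace $L$.

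\begin{lemma}\label{lem:MM}
Let $H$ be a connected graded Hopf algebra.
\begin{itemize}
\item[(a)] \cite[Theorem 4.4]{MM1965} If $K$ is a graded Hopf subalgebra, then $H\cong K\otimes (H/K^+H)$ as graded left $K$-modules, and similarly on the right.
\item[(b)] \cite[Proposition 3.9 and Theorem 6.11]{MM1965} If $\operatorname{char}\K>0$ and $H$ is generated as an algebra by a restricted subspace $L\subseteq P(H)$, then $P(H)=L$ and the natural map $u(L)\to H$ is an isomorphism.
\end{itemize}
\end{lemma}

The Noetherian property descends along free ring extensions. Part (a) therefore gives:

\begin{corollary}\label{cor:sub}
Every graded Hopf subalgebra of a Noetherian connected graded Hopf algebra is Noetherian, and hence affine.
\end{corollary}

\subsection{Homology of Lie algebras}\label{subsec:homology}
\quad

The Lie algebras denoted by $\g$ are ordinary ones: the bracket is alternating, and a grading introduces no signs. The antipode shows that $U(\g)$ is left Noetherian if and only if it is right Noetherian.

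Fix a basis $\{x_a\}$ of $\g$, with coordinate functions $\xi_a$. On the exterior algebra $\Lambda=\bigoplus_j\Lambda^j\g$, let $e_y$ be left multiplication by $y\in\g$, and let $\iota_a$ be contraction with $\xi_a$. The adjoint action of $y$ on $\Lambda$ is
\[
\lambda_y=\sum_b e_{[y,x_b]}\iota_b .
\]
We shorten a subscript $x_a$ to $a$.

Let $M$ be a $\g$-module, on which $y$ acts by $\rho_y$. The homology $\Ho_j(\g,M)=\Tor_j^{U(\g)}(\K,M)$ is computed by the Chevalley--Eilenberg complex $M\otimes\Lambda$, with differential
\begin{equation}\label{eq:CE}
\delta=\sum_b\rho_b\iota_b+\delta_0 .
\end{equation}
Here each operator acts on its own tensor factor, and
\[
\delta_0(y_1\wedge\dots\wedge y_j)=\sum_{r<s}(-1)^{r+s-1}[y_r,y_s]\wedge y_1\wedge\dots\wedge\widehat{y_r}\wedge\dots\wedge\widehat{y_s}\wedge\dots\wedge y_j .
\]
With these signs, Cartan's formula reads
\begin{equation}\label{eq:cartan}
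\delta e_y+e_y\delta=\rho_y+\lambda_y .
\end{equation}
In all sums of operators over the basis, only finitely many terms are non-zero on any given element.

\section{Irreducible Letters of a Graded Module}\label{sec:2}

In this section we put the graded Nakayama lemma in a form parallel to \cite[Sections 3 and 5]{JZ2026}. Let $A$ be a connected graded algebra and $M=\bigoplus_{n\ge0}M_n$ a graded left $A$-module. Choose a homogeneous basis of $M$, whose members we call \textit{letters}. Well-order it so that letters of smaller degree come first.

\begin{definition}
A letter is \textit{reducible} if it is congruent modulo $A^+M$ to a linear combination of smaller letters. Otherwise it is \textit{irreducible}.
\end{definition}

Reducible letters are redundant as generators.

\begin{lemma}\label{lem:letters}
The irreducible letters generate $M$, and their classes form a basis of $M/A^+M$. In particular, $M$ is finitely generated whenever $\dim M/A^+M<\infty$.
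\end{lemma}

\begin{proof}
Let $x$ be a reducible letter of degree $n$. Taking components of degree $n$, we can write $x$ as a combination of smaller letters plus an element of $\sum_{i>0}A_iM_{n-i}$. Each $M_{n-i}$ with $i>0$ is spanned by letters smaller than $x$. So $x$ lies in the submodule generated by the smaller letters. By induction along the well-order, the irreducible letters generate $M$, and hence their classes span $M/A^+M$. In a non-trivial linear relation among these classes, the greatest letter involved would be reducible. Thus the classes are independent.
\end{proof}

For $A=U(\g)$, with $\g$ positively graded, the number of irreducible letters is therefore $\dim\Ho_0(\g,M)$.

\section{Comultiplication on Divided Powers}\label{sec:3}

In this section $\g$ is an arbitrary Lie algebra, and we keep the notation of Subsection~\ref{subsec:homology}.

The divided power algebra $\Gamma$ on $\g$ has a basis of monomials $x^{(\nu)}=\prod_a x_a^{(\nu_a)}$, where $\nu$ runs through the finitely supported families of non-negative integers. It is a commutative Hopf algebra, with
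\[
x_a^{(r)}x_a^{(s)}=\binom{r+s}{r}x_a^{(r+s)},\qquad
\Delta(x^{(\nu)})=\sum_{\nu'+\nu''=\nu}x^{(\nu')}\otimes x^{(\nu'')} .
\]
Let $\Gamma^n$ be the span of the monomials with $\sum_a\nu_a=n$, and identify $\Gamma^1$ with $\g$. The spaces $\Gamma^n$ are the layers of the coradical filtration of $\Gamma$.

Let $\partial_a$ be the linear operator that lowers $\nu_a$ by one and kills the monomials with $\nu_a=0$. The component of $\Delta(v)$ in $\Gamma\otimes\Gamma^1$ is then $\sum_a\partial_av\otimes x_a$. Let $\mu_y$ be multiplication by $y\in\g$. We have
\begin{equation}\label{eq:weyl}
\partial_a\partial_b=\partial_b\partial_a,\qquad \mu_y\mu_z=\mu_z\mu_y,\qquad \partial_a\mu_y-\mu_y\partial_a=\xi_a(y).
\end{equation}
By these relations, $f\mapsto\sum_c\mu_{f(x_c)}\partial_c$ is a homomorphism of Lie algebras $\mathfrak{gl}(\g)\to\mathfrak{gl}(\Gamma)$. Hence each $\Gamma^n$ is a $\g$-module under
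\begin{equation}\label{eq:action}
\rho_y=\sum_c\mu_{[y,x_c]}\partial_c .
\end{equation}

We start with a lower bound in positive characteristic.

\begin{lemma}\label{lem:frobenius}
If $\operatorname{char}\K=p>0$, then $\dim\g\le\dim\Ho_0(\g,\Gamma^p)$.
\end{lemma}

\begin{proof}
Let $f_a:\Gamma^p\to\K$ take the coefficient of $x_a^{(p)}$. Among the products of a basis vector of $\g$ with a monomial of $\Gamma^{p-1}$, the only one that could involve $x_a^{(p)}$ is
\[
x_a\,x_a^{(p-1)}=p\,x_a^{(p)}=0 .
\]
Thus $f_a$ vanishes on $\mu_z(\Gamma^{p-1})$ for all $z\in\g$. By \eqref{eq:action} it vanishes on $\rho_y(\Gamma^p)$ for all $y\in\g$. The $f_a$ therefore induce linearly independent functionals on $\Ho_0(\g,\Gamma^p)$.
\end{proof}

For an upper bound we link the complexes of the different layers by means of the coproduct. Put
\[
W=\Gamma\otimes\Lambda,\qquad W_{n,j}=\Gamma^n\otimes\Lambda^j\g,\qquad \kappa=\sum_a e_a\partial_a .
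\]
Thus $\kappa$ splits off one factor of $\g$ by the coproduct and moves it into $\Lambda$. We have
\[
\delta:W_{n,j}\to W_{n,j-1},\qquad \kappa:W_{n,j}\to W_{n-1,j+1}.
\]
We place $W_{n,j}$ in homological degree $2n+j$, so that both maps lower this degree by one.

\begin{lemma}\label{lem:complex}
The operator $D=\delta+\kappa$ satisfies $D^2=0$.
\end{lemma}

\begin{proof}
We know that $\delta^2=0$. Also $\kappa^2=0$, because the $\partial_a$ commute, while the $e_a$ anticommute and have square zero. By \eqref{eq:cartan},
\begin{equation}\label{eq:anti}
\delta\kappa+\kappa\delta=\sum_a(\rho_a+\lambda_a)\partial_a+\sum_ae_a(\partial_a\delta-\delta\partial_a).
\end{equation}
The operator $\partial_a$ commutes with $\delta_0$ and with each $\iota_b$. So \eqref{eq:CE}, \eqref{eq:weyl} and \eqref{eq:action} give
\[
\partial_a\delta-\delta\partial_a=\sum_{b,c}\xi_a([x_b,x_c])\,\iota_b\partial_c .
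\]
The second sum in \eqref{eq:anti} is therefore
\[
\sum_{b,c}e_{[x_b,x_c]}\iota_b\partial_c=-\sum_c\lambda_c\partial_c .
\]
It follows that
\[
\delta\kappa+\kappa\delta=\sum_a\rho_a\partial_a=\sum_{a,c}\mu_{[x_a,x_c]}\partial_c\partial_a .
\]
In the last sum the terms with $a=c$ vanish, and the terms indexed by $(a,c)$ and $(c,a)$ cancel for $a\neq c$.
\end{proof}

This complex is exact in positive degrees, whatever the characteristic.

\begin{lemma}\label{lem:acyclic}
We have $\Ho_m(W,D)=0$ for all $m>0$.
\end{lemma}

\begin{proof}
Grade $W$ by multidegree, where the $a$-th entry of the multidegree counts the occurrences of $x_a$ in both tensor factors. Then $\kappa$ preserves the multidegree. Fix a non-zero multidegree, and an index $a$ at which it is positive. Let $\sigma_a$ be the operator on $\Gamma$ that raises $\nu_a$ by one. For $b\ne a$, the operators $e_b\partial_b$ and $\iota_a\sigma_a$ anticommute. Hence
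\[
\kappa\,\iota_a\sigma_a+\iota_a\sigma_a\,\kappa=e_a\iota_a\,\partial_a\sigma_a+\iota_ae_a\,\sigma_a\partial_a .
\]
Apply the right side to a basis element $x^{(\nu)}\otimes\omega$ of the given multidegree. If $x_a$ occurs in $\omega$, the first term acts as the identity and the second as zero. Otherwise $\nu_a>0$, the first term acts as zero, and the second acts as the identity. So $\kappa$ is exact in every non-zero multidegree.

Call $n+j$ the \textit{length} of $W_{n,j}$. It is preserved by $\kappa$ and lowered by $\delta$. Let $w\neq0$ be a $D$-cycle of degree $m>0$, and let $w'$ be its component of greatest length. This length is positive and $\kappa w'=0$. Thus $w'=\kappa v$ for some $v$ of the same length and of degree $m+1$. All components of the cycle $w-Dv$ have smaller length. By induction, $w$ is a boundary.
\end{proof}

We can now bound the coinvariants of a layer by the homology of the layers below it.

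\begin{proposition}\label{prop:bound}
For every $n\ge1$,
\[
\dim\Ho_0(\g,\Gamma^n)\le\sum_{i=0}^{n-1}\dim\Ho_{2(n-i)-1}(\g,\Gamma^i).
\]
\end{proposition}

\begin{proof}
The spaces $F_i=\bigoplus_{l\le i}\Gamma^l\otimes\Lambda$ are subcomplexes of $(W,D)$, with $F_{-1}=0$. The quotient $F_i/F_{i-1}$ is the Chevalley--Eilenberg complex of $\Gamma^i$ shifted by $2i$. Therefore
\[
\dim\Ho_{2n-1}(F_{n-1})\le\sum_{i=0}^{n-1}\dim\Ho_{2n-1-2i}(\g,\Gamma^i).
\]
The complex $W/F_{n-1}$ vanishes below degree $2n$. Its terms of degrees $2n$ and $2n+1$ are $W_{n,0}$ and $W_{n,1}$, and the map between them is $\delta$. Hence $\Ho_{2n}(W/F_{n-1})=\Ho_0(\g,\Gamma^n)$. Since $\Ho_{2n}(W)=0$ by Lemma~\ref{lem:acyclic}, the connecting homomorphism embeds this space in $\Ho_{2n-1}(F_{n-1})$.
\end{proof}

\section{Noetherian Enveloping Algebras of Graded Lie Algebras}\label{sec:4}

We now combine Sections~\ref{sec:2} and \ref{sec:3} with the chain condition. The first result holds in any characteristic.

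\begin{theorem}\label{thm:layers}
Let $\g=\bigoplus_{i\ge1}\g_i$ be a graded Lie algebra such that $U(\g)$ is Noetherian. Then $\Gamma^n$ is a finitely generated $U(\g)$-module for every $n\ge0$.
\end{theorem}

\begin{proof}
Choose the basis $\{x_a\}$ homogeneous, and give $x^{(\nu)}$ the degree $\sum_a\nu_a|x_a|$. By \eqref{eq:action}, each $\Gamma^n$ is a non-negatively graded module over the connected graded algebra $U(\g)$.

We use induction on $n$, starting from $\Gamma^0=\K$. Suppose that $\Gamma^0,\dots,\Gamma^{n-1}$ are finitely generated. By \eqref{eq:tor}, each of their homology groups is finite-dimensional. Proposition~\ref{prop:bound} shows that $\Ho_0(\g,\Gamma^n)$ is finite-dimensional. By Lemma~\ref{lem:letters}, the module $\Gamma^n$ has finitely many irreducible letters, and they generate it.
\end{proof}

In characteristic $p$ it remains to take $n=p$.

\begin{theorem}\label{thm:positive}
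Let $\operatorname{char}\K=p>0$, and let $\g=\bigoplus_{i\ge1}\g_i$ be a graded Lie algebra. If $U(\g)$ is Noetherian, then $\g$ is finite-dimensional.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:layers}, the space $\Ho_0(\g,\Gamma^p)$ is finite-dimensional. Apply Lemma~\ref{lem:frobenius}.
\end{proof}

More general gradings reduce to positive ones. No finiteness of the homogeneous components is assumed below.

\begin{theorem}\label{thm:A}
Let $\operatorname{char}\K>0$, let $G$ be a torsion-free abelian group, and let $\g=\bigoplus_{\alpha\in G}\g_\alpha$ be a graded Lie algebra. Then the following conditions are equivalent:
\begin{itemize}
\item[(a)] $U(\g)$ is Noetherian;
\item[(b)] $U(\g_0)$ is Noetherian and $\dim\g/\g_0<\infty$.
\end{itemize}
In particular, if $\dim\g_0<\infty$, then $U(\g)$ is Noetherian if and only if $\dim\g<\infty$.
\end{theorem}

\begin{proof}
(a) $\Rightarrow$ (b). Let $\h$ be a subalgebra of $\g$. By the Poincar\'e--Birkhoff--Witt theorem, $U(\g)$ is free over $U(\h)$ and $\g\cap U(\g)\h=\h$. The first fact shows that $U(\h)$ is Noetherian. The second shows that $\g$ has the ascending chain condition on subalgebras, so $\h$ is finitely generated.

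Choose a total order on $G$ compatible with addition, and let $\g_+=\bigoplus_{\alpha>0}\g_\alpha$. This subalgebra has finitely many homogeneous generators, say of degrees $\alpha_1,\dots,\alpha_r>0$. These degrees generate a free abelian group $G'$ of finite rank, and no non-empty sum of them is zero. By Gordan's theorem of the alternative, applied in $G'\otimes\mathbb Q$, there is a homomorphism $\varphi:G'\to\mathbb Z$ with $\varphi(\alpha_i)>0$ for all $i$. Through $\varphi$, the Lie algebra $\g_+$ is graded by the positive integers. It is finite-dimensional by Theorem~\ref{thm:positive}. Reversing the order gives the same conclusion for $\bigoplus_{\alpha<0}\g_\alpha$.

(b) $\Rightarrow$ (a). The subspace
\begin{equation}\label{eq:ideal}
\mathfrak a=\sum_{\alpha\ne0}\bigl(\g_\alpha+[\g_\alpha,\g_{-\alpha}]\bigr)
\end{equation}
is a finite-dimensional ideal, and $\g=\g_0+\mathfrak a$. The centralizer $\mathfrak c$ of $\mathfrak a$ in $\g_0$ is then an ideal of finite codimension in $\g$, and $U(\mathfrak c)$ is Noetherian. Filter $U(\g)$ by placing $\mathfrak c$ in degree zero and a complement of $\mathfrak c$ in degree one. The associated graded ring is generated over $U(\mathfrak c)$ by finitely many elements of its centre. So it is Noetherian, and hence so is $U(\g)$.

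The last assertion follows because finite-dimensional Lie algebras have Noetherian enveloping algebras.
\end{proof}

For simple Lie algebras no hypothesis on $\g_0$ is needed. This gives a counterpart in characteristic $p$ of the theorem of Andruskiewitsch and Mathieu \cite{AM2024}.

\begin{corollary}\label{cor:simple}
Let $\operatorname{char}\K>0$, and let $\g$ be an infinite-dimensional simple Lie algebra. If $\g$ has a grading by a torsion-free abelian group with $\g\ne\g_0$, then $U(\g)$ is not Noetherian.
\end{corollary}

\begin{proof}
Otherwise \eqref{eq:ideal} would be a non-zero finite-dimensional ideal of $\g$.
\end{proof}

\section{Primitive Elements of a Noetherian Hopf Algebra}\label{sec:5}

Throughout this section, $\operatorname{char}\K=p>0$ and $H$ is a Noetherian connected graded Hopf algebra. We show that the degrees of its primitive elements lie in one of the sets
\[
\Sigma_N=\{\,c\,p^j\mid 1\le c\le N,\ j\ge0\,\},\qquad N\ge 1 .
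\]
The gaps in such a set tend to infinity.

\begin{lemma}\label{lem:gaps}
Let $N,B\ge1$. If $s\in\Sigma_N$ is sufficiently large, then none of $s+1,\dots,s+B$ belongs to $\Sigma_N$.
\end{lemma}

\begin{proof}
Choose $m$ with $p^m>B$. Every member of $\Sigma_N$ greater than $Np^m$ is divisible by $p^m$.
\end{proof}

The even primitive elements generate a restricted enveloping algebra. To apply Theorem~\ref{thm:positive}, we lift the chain condition from it to an ordinary enveloping algebra.

\begin{lemma}\label{lem:even}
There is an $N$ such that the degree of every non-zero even primitive element of $H$ lies in $\Sigma_N$.
\end{lemma}

\begin{proof}
Let $L$ be the span of the even primitive elements, and let $K$ be the Hopf subalgebra that it generates. No signs occur in $K$, and $P(K)=L$. By Corollary~\ref{cor:sub}, the algebra $K$ is Noetherian and is generated by finitely many homogeneous elements of $L$. Let $\g\subseteq L$ be the Lie subalgebra generated by these elements, without using $p$-th powers. Then $U(\g)$ is affine, and there is a surjection of connected graded Hopf algebras
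\[
\pi:U(\g)\longrightarrow K
\]
which is injective on $\g$.

Take a homogeneous basis $\{x_a\}$ of $\g$, and let $\widehat\g\subseteq U(\g)$ be the span of all $x_a^{p^j}$ with $j\ge0$. These elements are primitive. Since $\ad(y^p)=(\ad y)^p$, we have $[\widehat\g,\widehat\g]\subseteq\g$. Jacobson's formula for the $p$-th power of a sum then shows that $\widehat\g$ is restricted. We apply Lemma~\ref{lem:MM}(b) to $\widehat\g\subseteq U(\g)$ and to $\pi(\widehat\g)\subseteq K$, and obtain
\[
U(\g)=u(\widehat\g),\qquad \pi(\widehat\g)=L,\qquad K=u(L).
\]
Consequently, $\ker\pi$ is the ideal generated by the graded subspace $Z=\widehat\g\cap\ker\pi$. Moreover,
\[
[\g,Z]\subseteq\g\cap\ker\pi=0,
\]
so $Z$ is central in $U(\g)$.

The algebra $K$ is finitely presented, being Noetherian and connected graded. As $U(\g)$ is affine, $\ker\pi$ is finitely generated as a two-sided ideal. It is therefore generated by finitely many homogeneous elements $z_1,\dots,z_r\in Z$. Applying Lemma~\ref{lem:graded}(a) $r$ times, we find that $U(\g)$ is Noetherian.

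By Theorem~\ref{thm:positive}, $\g$ is finite-dimensional. Let $N\ge 1$ bound the degrees of the $x_a$. The space $L=\pi(\widehat\g)$ is spanned by the elements $\pi(x_a)^{p^j}$, whose degrees lie in $\Sigma_N$.
\end{proof}

The gaps also control the odd primitive elements.

\begin{lemma}\label{lem:odd}
The odd primitive elements of $H$ occur in only finitely many degrees.
\end{lemma}

\begin{proof}
We may assume that $p$ is odd. Suppose that $y_1,y_2,\dots$ are non-zero odd primitive elements of degrees $s_1<s_2<\cdots$, and take $N$ as in Lemma~\ref{lem:even}. By Ramsey's theorem we may pass to a subsequence for which one of the following cases holds.

\medskip
\noindent
\textit{Case 1}: $s_i+s_j\in\Sigma_N$ for all $i<j$. Then $s_1+s_j$ and $s_2+s_j$ lie in $\Sigma_N$ for all $j>2$. This contradicts Lemma~\ref{lem:gaps} with $B=s_2-s_1$.

\medskip
\noindent
\textit{Case 2}: $s_i+s_j\notin\Sigma_N$ for all $i<j$. Then the even primitive element $[y_i,y_j]$ is zero for $i\ne j$. Hence $y_i^2=\frac12[y_i,y_i]$ is a primitive element commuting with every $y_j$. Let $E_n$ be the Hopf subalgebra generated by $y_1,\dots,y_n$. The elements
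\[
y_i,\qquad y_i^{2p^l}\qquad(1\le i\le n,\ l\ge0)
\]
span a restricted subspace of $P(E_n)$ which generates $E_n$. By Lemma~\ref{lem:MM}(b), this subspace is all of $P(E_n)$. It has no non-zero element of degree $s_{n+1}$, so $y_{n+1}\notin E_n$. Thus $\bigcup_nE_n$ is a graded Hopf subalgebra which is not affine, contrary to Corollary~\ref{cor:sub}.
\end{proof}

The triangular form of the coproduct now shows that a primitive element followed by a long gap is central.

\begin{proposition}\label{prop:central}
If $H\ne\K$, then $H$ contains a non-zero homogeneous central primitive element.
\end{proposition}

\begin{proof}
Choose $B\ge1$ such that $H$ is generated in degrees at most $B$. Let $T$ be the set of degrees of the non-zero homogeneous primitive elements. By \eqref{eq:triangular}, $T$ contains the least positive degree in which $H$ is non-zero. By Lemmas~\ref{lem:even} and \ref{lem:odd}, we have $T\subseteq\Sigma_N$ for some $N$. Hence there is $s\in T$ such that
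\[
s+1,\dots,s+B\notin T .
\]
Indeed, we take $s=\max T$ if $T$ is finite, and use Lemma~\ref{lem:gaps} otherwise.

Let $x\ne0$ be primitive of degree $s$. We prove by induction on $n$ that $[h,x]=0$ for all $h\in H_n$ with $0\le n\le B$. This is clear for $n=0$. Let $n>0$, and write $\Delta(h)$ as in \eqref{eq:triangular}. By the induction hypothesis, $h'\otimes1$ and $1\otimes h''$ have zero graded commutator with both $x\otimes1$ and $1\otimes x$. The same then holds for their product $h'\otimes h''$. Therefore
\[
\Delta([h,x])=[\Delta(h),\,x\otimes1+1\otimes x]=[h,x]\otimes1+1\otimes[h,x].
\]
So $[h,x]$ is primitive of degree $s+n\notin T$, and it must vanish. Since $H$ is generated in degrees at most $B$, the element $x$ is central.
\end{proof}

\section{A Noetherian Connected Graded Hopf Algebra Has Finite Gelfand--Kirillov Dimension}\label{sec:6}

Let $H$ be a connected graded Hopf algebra, and let $x\ne0$ be homogeneous, central and primitive. Then $Hx=xH$ is a graded Hopf ideal, so $H/Hx$ is again a connected graded Hopf algebra. The subalgebra $\K[x]$ generated by $x$ is a graded Hopf subalgebra. It is either a polynomial ring or a truncated polynomial ring $\K[t]/(t^m)$ with $m\ge2$. By Lemma~\ref{lem:MM}(a), $H$ is free over $\K[x]$ on both sides, and
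\begin{equation}\label{eq:factor}
H\cong\K[x]\otimes H/Hx
\end{equation}
as graded vector spaces.

\begin{definition}
A \textit{central series} of $H$ is a finite sequence $x_1,\dots,x_n$ of homogeneous elements which generate the ideal $H^+$, such that the image of each $x_i$ in $H/(x_1,\dots,x_{i-1})$ is non-zero, central and primitive. The \textit{height} $m_i\in\{2,3,\dots,\infty\}$ is the dimension of the subalgebra generated by this image.
\end{definition}

We can now answer Question~1 in positive characteristic.

\begin{theorem}\label{thm:B}
Let $\operatorname{char}\K>0$, and let $H$ be a connected graded Hopf algebra over $\K$. Then the following conditions are equivalent:
\begin{itemize}
\item[(a)] $H$ is left or right Noetherian;
\item[(b)] $H$ has a central series $x_1,\dots,x_n$.
\end{itemize}
When they hold, the Hilbert series of $H$ is
\begin{equation}\label{eq:hilbert}
\sum_{l\ge0}(\dim H_l)\,t^l=\prod_{m_i=\infty}\frac1{1-t^{|x_i|}}\ \prod_{m_i<\infty}\frac{1-t^{m_i|x_i|}}{1-t^{|x_i|}},
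\end{equation}
and $\GKdim H$ is the number of indices $i$ with $m_i=\infty$.
\end{theorem}

\begin{proof}
(a) $\Rightarrow$ (b). As noted in Section~\ref{sec:1}, $H$ is Noetherian on both sides. Suppose that $x_1,\dots,x_{i-1}$ have been chosen and that $H/(x_1,\dots,x_{i-1})\ne\K$. This quotient is a Noetherian connected graded Hopf algebra. By Proposition~\ref{prop:central} it has a non-zero homogeneous central primitive element, and we let $x_i$ be a homogeneous lift. The ideals $(x_1,\dots,x_i)$ increase strictly, so the process stops. It can stop only at $H^+$.

(b) $\Rightarrow$ (a). Apply Lemma~\ref{lem:graded}(a) $n$ times, starting from $H/H^+=\K$.

Formula \eqref{eq:hilbert} follows from \eqref{eq:factor} by induction on $n$. If exactly $d$ heights are infinite, it shows that $\sum_{j\le l}\dim H_j$ lies between two positive multiples of $l^d$ for $l\ge 1$. Since $H$ is affine, $\GKdim H=d$.
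\end{proof}

\section{The Gorenstein Property and Loop Space Homology}\label{sec:7}

A central series allows homological properties to be lifted from $\K$ to $H$ one step at a time.

\begin{theorem}\label{thm:C}
Let $\operatorname{char}\K>0$, and let $H$ be a left or right Noetherian connected graded Hopf algebra over $\K$. Then $H$ is Artin--Schelter Gorenstein of dimension $\GKdim H$. It is also Auslander--Gorenstein and Cohen--Macaulay.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:B}, $H$ has a central series $x_1,\dots,x_n$. We prove the first assertion by induction on $n$, the case $n=0$ being trivial. As $H$ has a graded anti-automorphism, it suffices to consider left modules.

Put $x=x_1$ and $\overline H=H/Hx$. By induction, $\overline H$ is Artin--Schelter Gorenstein of dimension $d=\GKdim\overline H$. For a left $\overline H$-module $M$ we use the change of rings spectral sequence
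\begin{equation}\label{eq:ss}
\Ext^i_{\overline H}\bigl(M,\Ext^j_H(\overline H,H)\bigr)\ \Longrightarrow\ \Ext_H^{i+j}(M,H).
\end{equation}
Recall that $H$ is free over $\K[x]$ on both sides.

\medskip
\noindent
\textit{Case 1}: $x$ has infinite height. Then $x$ is not a zero divisor, and $\GKdim H=d+1$. Right multiplication by $x$ gives a free resolution of $\overline H$ of length one. So $\Ext^j_H(\overline H,H)=0$ for $j\ne1$, and $\Ext^1_H(\overline H,H)=H/xH$. The left action on the latter is twisted by the automorphism $h\mapsto(-1)^{|x||h|}h$, so it is a free $\overline H$-module of rank one. By \eqref{eq:ss},
\[
\Ext^{i}_H(\K,H)\cong\Ext^{i-1}_{\overline H}(\K,\overline H)\qquad\text{for all } i .
\]
By Lemma~\ref{lem:graded}(b), $H$ has injective dimension $d+1$, as required.

\medskip
\noindent
\textit{Case 2}: $x$ has finite height $m$. Then $\GKdim H=d$. Multiplications by $x$ and by $x^{m-1}$, taken alternately on either side, form an exact complex of copies of $H$. The right multiplications give a free resolution of $\overline H$, and applying $\Hom_H(-,H)$ gives the left multiplications. Hence $\Ext^j_H(\overline H,H)=0$ for $j>0$, and
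\[
\Hom_H(\overline H,H)=x^{m-1}H=Hx^{m-1}\cong\overline H .
\]
By \eqref{eq:ss}, we have $\Ext^i_H(M,H)\cong\Ext^i_{\overline H}(M,\overline H)$ for every $\overline H$-module $M$. An arbitrary $H$-module $V$ has a finite filtration by the submodules $x^lV$, whose factors are $\overline H$-modules. So $H$ has injective dimension at most $d$. Taking $M=\K$ completes the induction.

\medskip
Finally, let $Q\ne H^+$ be a graded prime ideal, and let $i$ be least with $x_i\notin Q$. The image of $x_i$ in $H/Q$ is a non-zero homogeneous normal element of positive degree. The second assertion now follows from Lemma~\ref{lem:zhang}.
\end{proof}

For a simply connected space $X$, the Pontryagin algebra $\Ho_*(\Omega X;\mathbb F_p)$ is a connected graded Hopf algebra. Theorem~\ref{thm:B} therefore gives a mod $p$ counterpart of the rational theorem of B{\o}gvad and Halperin \cite{BH1986}. It needs no finiteness assumption on $X$.

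\begin{corollary}\label{cor:loops}
Let $X$ be a simply connected space such that $\Ho_*(\Omega X;\mathbb F_p)$ is left or right Noetherian. Then the mod $p$ Poincar\'e series of $\Omega X$ is a finite product of the form \eqref{eq:hilbert}. In particular, the mod $p$ Betti numbers of $\Omega X$ grow at most polynomially.
\end{corollary}

We end by recording the limits of the argument.

\begin{remark}\label{rmk:limits}
(a) In the proof of Theorem~\ref{thm:positive}, the characteristic enters only through Lemma~\ref{lem:frobenius}. In characteristic zero, Theorem~\ref{thm:layers} still shows that all symmetric powers of the adjoint module are finitely generated, but this gives us no bound on $\dim\g$.

\noindent
(b) The grading enters that proof only through Lemma~\ref{lem:letters}. Proposition~\ref{prop:bound} holds for every Lie algebra. In general, however, a module with finite-dimensional coinvariants need not be finitely generated, so the induction in Theorem~\ref{thm:layers} does not carry over to ungraded Lie algebras.
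\end{remark}

\end{document}
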